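\documentclass[12pt, a4paper]{amsart}

\usepackage{amsmath}
\usepackage{amssymb}
\usepackage{enumerate}
\usepackage{hyperref}

\title{Homological dimension and profinitely solitary arithmetic groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\numberwithin{equation}{section}

\newcommand{\alg}[1]{\mathbf{#1}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\bbC}{\mathbb{C}}
\newcommand{\bbA}{\mathbb{A}}
\newcommand{\bbF}{\mathbb{F}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fn}{\mathfrak{n}}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\vhd}{vhd}
\DeclareMathOperator{\St}{St}
\DeclareMathOperator{\Hom}{Hom}
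\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Sp}{Sp}

\begin{document}

\begin{abstract}
We show that a simply connected Chevalley group over $\Z$ of rank at least three is determined, among all finitely generated residually finite groups, by its finite quotients and its virtual homological dimension. Over other rings of integers, we classify the groups sharing these invariants up to commensurability. Both results follow from a dimension rigidity theorem: a Zariski dense subgroup of full homological dimension in an irreducible higher rank lattice has finite index, except possibly if rational and real rank both equal two. For the same lattices, we solve the cohomological version of Grothendieck's problem on profinite completions.
\end{abstract}

\maketitle

\section{Introduction}

Let $K$ be a number field and let $\alg{G}$ be a simply connected absolutely almost simple $K$-group. We write $X$ for the symmetric space of the Lie group $\prod_{v \mid \infty} \alg{G}(K_v)$ and $\rank_\infty \alg{G}$ for its real rank. By Borel--Serre~\cite{BS}, each arithmetic subgroup $\Gamma \subset \alg{G}(K)$ has virtual homological dimension
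\[ \vhd \Gamma = \nu(\alg{G}) := \dim X - \rank_K \alg{G}. \]
Here $\vhd$ is the largest degree in which a torsion-free subgroup of finite index has nonzero homology with some coefficient module.

\begin{definition}
We call $\alg{G}$ \emph{admissible} if $\rank_\infty \alg{G} \ge 3$ or if $\rank_\infty \alg{G} > \rank_K \alg{G}$.
\end{definition}

So a higher rank group is admissible unless $\rank_\infty \alg{G} = \rank_K \alg{G} = 2$, and this can only happen if $K$ is $\Q$ or imaginary quadratic.

Two groups are \emph{profinitely commensurable} if their profinite completions have isomorphic open subgroups. A group is \emph{profinitely solitary} in a class of groups if it is commensurable with every profinitely commensurable member of the class. Assuming the congruence subgroup property (CSP), by which we mean finiteness of the congruence kernel, Kammeyer and Kionke~\cite{KK} used adelic superrigidity to decide when two lattices in a higher rank simple Lie group are profinitely commensurable. One would like to compare a lattice not just with other lattices, but with all finitely generated residually finite groups. Spitler~\cite{Spitler, MS} showed that such a competitor virtually embeds into an arithmetic group. The difficulty is that the image might be \emph{thin}, meaning Zariski dense and of infinite index. For this reason, the solitude theorems in \cite{Kammeyer, KS, BK} are conditional on the absence of thin subgroups with the same profinite completion. Our main result says that a single integer distinguishes the arithmetic groups from these subgroups. We first state it for Chevalley groups.

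\begin{theorem}[Absolute classification] \label{thm:classification}
Let $\alg{G}$ be split and admissible. Let $\Delta$ be a finitely generated residually finite group which is profinitely commensurable with $\alg{G}(\cO_K)$. Then $\Delta$ is virtually torsion-free and
\[ \vhd \Delta \le \vhd \alg{G}(\cO_K). \]
Equality holds if and only if $\Delta$ is commensurable with $\alg{G}(\cO_L)$ for a number field $L$ which is locally isomorphic to $K$.
\end{theorem}

As in~\cite{KK}, number fields are \emph{locally isomorphic} if their rings of finite adeles are isomorphic. This forces $L \cong K$ if $K/\Q$ is Galois or of degree at most six~\cite{Perlis}. If $\cO_K$ has infinitely many units, the theorem covers all Cartan--Killing types, so it includes the Hilbert modular groups. Over $\Z$, commensurability can be improved to isomorphism.

\begin{theorem} \label{thm:over-z}
Let $\alg{G}$ be a simply connected almost simple Chevalley group scheme of rank at least three. If a finitely generated residually finite group $\Delta$ satisfies $\widehat{\Delta} \cong \widehat{\alg{G}(\Z)}$ and $\vhd \Delta = \vhd \alg{G}(\Z)$, then $\Delta \cong \alg{G}(\Z)$.
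\end{theorem}

Examples are $\SL_n(\Z)$ for $n \ge 4$, $\Sp_{2g}(\Z)$ for $g \ge 3$, $F_4(\Z)$, and $E_8(\Z)$. In general, an invariant besides the profinite completion is needed to single out the commensurability class. For instance, $E_8(\Z)$ is profinitely commensurable with a lattice in $E_{8(-24)}$ by~\cite{KK}.

Theorem~\ref{thm:general} below treats groups which need not be split. It has a particularly simple consequence if $\alg{G}$ is \emph{congruence rigid}, that is, if the pair $(K, \alg{G})$ is determined by its localizations at the finite places. These groups were investigated by Baumann and Kammeyer~\cite{BK}.

\begin{corollary} \label{cor:congruence-rigid}
Let $\alg{G}$ be admissible and congruence rigid with CSP. Then its arithmetic subgroups are profinitely solitary among all finitely generated residually finite groups of the same virtual homological dimension.
\end{corollary}

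Grothendieck~\cite{Grothendieck} asked whether a homomorphism of finitely presented residually finite groups which induces an isomorphism of profinite completions is an isomorphism. The answer is negative in general~\cite{BG}, and Platonov and Tavgen~\cite{PT} posed the problem for arithmetic targets with CSP. The profinite completion of a group is the fundamental group of the profinite homotopy type of its classifying space~\cite{AM}. This homotopy type also records the cohomology with finite coefficients. Once cohomology is taken into account, the answer is positive, and neither CSP nor a finiteness condition is required.

\begin{theorem}[Cohomological Grothendieck rigidity] \label{thm:grothendieck}
Let $\alg{G}$ be admissible, let $\Gamma \subset \alg{G}(K)$ be arithmetic, and let $\varphi \colon \Delta \to \Gamma$ be a homomorphism from a residually finite group. Suppose that $\widehat{\varphi}$ is an isomorphism and that
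\[ \varphi^* \colon H^{\nu(\alg{G})}(\Gamma; V) \longrightarrow H^{\nu(\alg{G})}(\Delta; V) \]
is injective for all finite $\Gamma$-modules $V$. Then $\varphi$ is an isomorphism.
\end{theorem}

In the same spirit, the groups $\alg{G}(\Z)$ in Theorem~\ref{thm:over-z} are determined by their profinite homotopy types alone; see Corollary~\ref{cor:homotopy-type}.

\smallskip

All these results rest on the following theorem on thin groups.

\begin{theorem}[Dimension rigidity] \label{thm:dimension}
Let $\alg{G}$ be admissible and let $\Gamma \subset \alg{G}(K)$ be arithmetic. If $\Lambda \subset \Gamma$ is a Zariski dense subgroup with $\vhd \Lambda = \vhd \Gamma$, then $\Lambda$ has finite index in $\Gamma$.
\end{theorem}

For cocompact $\Gamma$, this is a consequence of Poincar\'e duality; compare Strebel~\cite{Strebel}. For non-cocompact $\Gamma$, there are always subgroups of infinite index and full dimension, such as the stabilizers of minimal parabolic subgroups. In rank one there can even be Zariski dense ones, as the free subgroups of $\SL_2(\Z)$ show. The closest earlier work we know is due to Connell, McReynolds, and Wang~\cite{CMW}, who bound the homological dimension of discrete subgroups of infinite covolume in simple Lie groups by geometric methods.

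Our argument is algebraic. A top degree cycle of $\Lambda$ defines a function on the apartments of the rational Tits building. Wherever this function is nonzero, $\Lambda$ has to meet certain Levi subgroups. Taking commutators between the Levi subgroups of different apartments, we find a lattice of a horospherical group inside $\Lambda$. We conclude with the arithmeticity criterion that goes back to Raghunathan, Venkataramana, and Oh, in the general form proven by Benoist and Miquel~\cite{BM}.

Two limitations should be stated. We do not decide whether any higher rank lattice is profinitely rigid without the hypothesis on the dimension. Moreover, our proof does not apply if rational and real rank both equal two, which leaves out $\SL_3(\Z)$, $\Sp_4(\Z)$, and $G_2(\Z)$.

\subsection*{Structure of the article}
Section~\ref{sec:tools} translates top degree homology into modular symbols and extracts elements of $\Lambda$ from them. Dimension rigidity is proven in Section~\ref{sec:dimension}. Theorem~\ref{thm:classification} and Corollary~\ref{cor:congruence-rigid} follow in Section~\ref{sec:classification}, and Theorems~\ref{thm:over-z} and~\ref{thm:grothendieck} in Section~\ref{sec:consequences}.

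\section{Tools from the homology of arithmetic groups} \label{sec:tools}

In view of restriction of scalars, it is convenient to work over $\Q$. In this section, $\alg{G}$ is a simply connected almost $\Q$-simple $\Q$-group with Lie algebra $\fg$, symmetric space $X$, and $\Q$-rank $r$. We set $\nu = \dim X - r$. We fix a neat arithmetic subgroup $\Gamma \subset \alg{G}(\Q)$ and an arbitrary subgroup $\Lambda \subset \Gamma$. For the structure theory of reductive groups, we refer to~\cite{BT}.

The \emph{Steinberg module} $\St(\alg{G})$ is the group of reduced $(r-1)$-cycles in the Tits building of $\alg{G}$ over $\Q$. For $r = 0$ it is the trivial module $\Z$. The chambers of the building are the minimal parabolic $\Q$-subgroups. A maximal $\Q$-split torus $\alg{S}$ defines an apartment, and its fundamental cycle $[\alg{S}] \in \St(\alg{G})$ is well defined up to sign. By the Solomon--Tits theorem, the apartments through any one chamber give a basis of $\St(\alg{G})$. We adapt the modular symbols of Ash and Rudolph~\cite{AR} to subgroups of infinite index.

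\begin{definition}
Let $A$ be a $\Lambda$-module. A \emph{$\Lambda$-symbol} with values in $A$ is a $\Lambda$-homomorphism $c \colon \St(\alg{G}) \to A$ such that for each $s \in \St(\alg{G})$, the set $\{\gamma \in \Gamma : c(\gamma s) \neq 0\}$ consists of finitely many cosets $\Lambda\gamma$.
\end{definition}

\begin{lemma} \label{lem:symbols}
The group of $\Lambda$-symbols with values in $A$ is isomorphic to $H_\nu(\Lambda; A)$, naturally in $A$.
\end{lemma}

\begin{proof}
The Lie group $\alg{G}(\R)$ is connected, so it preserves the orientation of $X$. By \cite[Section~11.4]{BS}, the group $\Gamma$ is therefore a duality group of dimension $\nu$ with dualizing module $\St(\alg{G})$. Choose a resolution $F_*$ of $\Z$ of length $\nu$ by finitely generated projective $\Z\Gamma$-modules. Dualizing gives an exact sequence $F_{\nu-1}^* \to F_\nu^* \to \St(\alg{G}) \to 0$. Hence for every $\Gamma$-module $V$, we have
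\[ \Hom_\Gamma(\St(\alg{G}), V) \cong \ker(F_\nu \otimes_\Gamma V \to F_{\nu-1} \otimes_\Gamma V) = H_\nu(\Gamma; V). \]
For $V = \Z\Gamma \otimes_\Lambda A$, the right hand side is $H_\nu(\Lambda; A)$ by Shapiro's lemma. The elements of the left hand side are precisely the maps
\[ s \longmapsto \sum_{\Lambda\gamma \in \Lambda \backslash \Gamma} \gamma^{-1} \otimes c(\gamma s), \]
where $c$ is a $\Lambda$-symbol.
\end{proof}

For the rest of the section, let $r \ge 1$ and let $c$ be a nonzero $\Lambda$-symbol. We call a maximal $\Q$-split torus $\alg{S}$, as well as its apartment, \emph{visible} if $c([\alg{S}]) \neq 0$. The next lemma shows that visible tori are abundant.

\begin{lemma} \label{lem:dense}
There are a visible torus $\alg{S}$ and a minimal parabolic $\Q$-subgroup $\alg{P} \supset \alg{S}$ with unipotent radical $\alg{N}$ such that
\[ D = \{ n \in \alg{N}(\Q) : n\alg{S}n^{-1} \text{ is visible} \} \]
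is Zariski dense in $\alg{N}$.
\end{lemma}

\begin{proof}
Since $c \neq 0$, there is a visible apartment $\Sigma$. Let $C_1, \dots, C_m$ be its chambers. The chambers of the building are the $\Q$-points of an irreducible flag variety, and those which are opposite to all the $C_i$ form a Zariski dense subset. For such a chamber $C$, let $\Sigma(C_i, C)$ be the apartment containing $C_i$ and $C$. Then
\begin{equation} \label{eq:cone}
[\Sigma] = \sum_{i=1}^m \pm [\Sigma(C_i, C)].
\end{equation}
Indeed, the apartments through $C$ give a basis of $\St(\alg{G})$, and each of them contains exactly one chamber opposite to $C$. So the coordinates of a cycle in this basis are, up to sign, its coefficients at the chambers opposite to $C$.

By \eqref{eq:cone}, one of the apartments $\Sigma(C_i, C)$ is visible. Thus there is an index $i$ such that $\Sigma(C_i, C)$ is visible for a Zariski dense set of chambers $C$. Pick one chamber $C_0$ from this set, put $\alg{P} = C_i$, and let $\alg{S}$ be the torus of $\Sigma(C_i, C_0)$. The assertion follows because $n \mapsto nC_0$ is a $\Q$-isomorphism from $\alg{N}$ onto the open subvariety of parabolic subgroups opposite to $\alg{P}$.
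\end{proof}

Let $\alg{S} \subset \alg{P}$ be a maximal $\Q$-split torus in a minimal parabolic $\Q$-subgroup. We write $\alg{P} = \alg{M}\alg{N}$, where $\alg{M}$ is the centralizer of $\alg{S}$. We denote the root spaces by $\fg_\rho$ and the Lie algebra of $\alg{N}$ by $\fn$. For a simple root $\delta$, we use the following notation.
\begin{itemize}
\item $\alg{U}_{\pm\delta}$ is the unipotent group with Lie algebra $\fg_{\pm\delta} \oplus \fg_{\pm 2\delta}$.
\item $\alg{G}_\delta$ is the group generated by $\alg{U}_\delta$ and $\alg{U}_{-\delta}$. It is simply connected and almost $\Q$-simple of $\Q$-rank one.
\item $\alg{N}^\delta \subset \alg{N}$ is the unipotent radical of the maximal parabolic subgroup whose Levi factor omits $\delta$. Its roots are those with positive $\delta$-coefficient.
\end{itemize}
The Lie algebra $\fn$ is generated by the simple root spaces. Consequently, $\Lie \alg{N}^\delta$ is the ideal of $\fn$ generated by $\fg_\delta$. As a Lie algebra, $\Lie \alg{N}^\delta$ is generated by the root spaces with $\delta$-coefficient one.

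We shall also use that $\fg_\delta$ is irreducible over $\Q$ as an $\alg{M}$-module. Indeed, by \cite{ABS} it is the sum over $\overline{\Q}$ of pairwise non-isomorphic irreducible modules, one for each absolute simple root restricting to $\delta$, and the Galois group permutes these transitively.

\begin{lemma} \label{lem:centralizer}
If $\alg{S}$ is visible, then $\Lambda \cap \alg{M}$ has finite index in $\Gamma \cap \alg{M}$.
\end{lemma}

\begin{proof}
The group $\alg{M}(\Q)$ fixes the apartment of $\alg{S}$ pointwise. So $c(\gamma[\alg{S}]) \neq 0$ for all $\gamma \in \Gamma \cap \alg{M}$, and these elements lie in finitely many cosets of $\Lambda$.
\end{proof}

If $r = \rank_\R \alg{G}$, then $\Gamma \cap \alg{M}$ is trivial and we need the following substitute. We call an element \emph{loxodromic} if the hyperbolic part of its real Jordan decomposition is nontrivial.

\begin{lemma} \label{lem:rank-one}
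Suppose $r = \rank_\R \alg{G}$. Let $\alg{S}$ be visible and let $\delta$ be a simple root. Then one of the following holds.
\begin{enumerate}[(i)]
\item \label{it:lox} $\Lambda \cap \alg{G}_\delta$ contains a loxodromic element.
\item \label{it:minus} $\Lambda \cap \alg{G}_\delta$ is a finite index subgroup of $\Gamma \cap \alg{U}_{-\delta}$.
\item \label{it:plus} $\Lambda \cap \alg{G}_\delta$ is a finite index subgroup of $\Gamma \cap \alg{U}_{\delta}$.
\end{enumerate}
In the first two cases, $\Lambda \cap \alg{G}_\delta$ is not contained in $\alg{P}$.
\end{lemma}

\begin{proof}
Put $\Gamma' = \Gamma \cap \alg{G}_\delta$ and $\Lambda' = \Lambda \cap \alg{G}_\delta$. The group $\alg{G}_\delta$ has real rank one. So $\Gamma'$ has dimension $\nu' = \dim \alg{U}_\delta$, and since $\Gamma'$ is neat, its intersection with a minimal parabolic $\Q$-subgroup of $\alg{G}_\delta$ lies in the unipotent radical. This already shows the last sentence of the lemma.

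\medskip
Step 1: \emph{$c$ restricts to a nonzero $\Lambda'$-symbol for $\alg{G}_\delta$.}\\[1ex]
The module $\St(\alg{G}_\delta)$ consists of the formal sums of minimal parabolic $\Q$-subgroups of $\alg{G}_\delta$ whose coefficients add up to zero. Let $p^\pm$ be the minimal parabolic subgroups of $\alg{G}_\delta$ containing $\alg{U}_{\pm\delta}$. We recall the usual map from $\St(\alg{G}_\delta)$ to $\St(\alg{G})$; compare~\cite{Reeder}.

Let $h$ be the part of the chain $[\alg{S}]$ that is supported on the half apartment of chambers containing $\alg{U}_\delta$. It is fixed by $p^+(\Q)$. Its boundary is supported on the wall of $\delta$, which $\alg{G}_\delta(\Q)$ fixes pointwise. Hence $g \cdot p^+ \mapsto gh$ defines a $\alg{G}_\delta(\Q)$-homomorphism $\iota \colon \St(\alg{G}_\delta) \to \St(\alg{G})$. The reflection in the wall exchanges the two half apartments and sends $[\alg{S}]$ to $-[\alg{S}]$, so that $\iota(p^+ - p^-) = [\alg{S}]$. Therefore $c' = c \circ \iota$ is a $\Lambda'$-symbol with $c'(p^+ - p^-) \neq 0$. By Lemma~\ref{lem:symbols}, we have $H_{\nu'}(\Lambda'; A) \neq 0$.

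\medskip
Step 2: \emph{If \eqref{it:lox} fails, then $\Lambda'$ has finite index in $\Gamma' \cap q$ for a minimal parabolic $\Q$-subgroup $q$ of $\alg{G}_\delta$.}\\[1ex]
In a faithful $\Q$-representation, the eigenvalues of an element of $\Lambda'$ are algebraic integers all of whose conjugates have absolute value one. They are roots of unity by Kronecker's theorem, hence equal to one by neatness. So $\Lambda'$ is unipotent and lies in the unipotent radical of some $q$. Its homological dimension is its Hirsch length, which by Step~1 is the full dimension $\nu'$ of this radical.

\medskip
Step 3: \emph{We have $q = p^+$ or $q = p^-$.}\\[1ex]
Let $c_q \colon \St(\alg{G}_\delta) \to \Z$ be the coefficient of $q$. By Step~2, this is a nonzero $\Lambda'$-symbol. The group $\Lambda'$ is the fundamental group of a closed orientable nilmanifold of dimension $\nu'$. So $H_{\nu'}(\Lambda'; \Z) \cong \Z$, and every element of $H_{\nu'}(\Lambda'; A) \cong A^{\Lambda'}$ is the image of the fundamental class under a $\Lambda'$-homomorphism $\Z \to A$. Let $c_0$ be the symbol of the fundamental class. By naturality in Lemma~\ref{lem:symbols}, the symbol $c'$ factors through $c_0$, whence $c_0(p^+ - p^-) \neq 0$. As $c_q$ is a nonzero multiple of $c_0$, we obtain $c_q(p^+ - p^-) \neq 0$.
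\end{proof}

\section{Dimension rigidity} \label{sec:dimension}

We keep $\alg{G}$, $\Gamma$, $\Lambda$, $r$, and $\nu$ as in the previous section. The technical core of the article is the following theorem, in which $\Lambda$ is neither assumed to be finitely generated nor to be Zariski dense.

\begin{theorem} \label{thm:horospherical}
Suppose that $1 \le r < \rank_\R \alg{G}$ or that $r \ge 3$. If $H_\nu(\Lambda; A) \neq 0$ for some $\Lambda$-module $A$, then $\Lambda$ contains a lattice in the unipotent radical of a proper parabolic $\Q$-subgroup of $\alg{G}$.
\end{theorem}

\begin{proof}
Lemma~\ref{lem:symbols} provides a nonzero $\Lambda$-symbol. Choose $\alg{S}$, $\alg{P} = \alg{M}\alg{N}$, and $D$ as in Lemma~\ref{lem:dense}, and note that $1 \in D$. Let $\alg{U}$ be the Zariski closure of $\Lambda \cap \alg{N}$. Since $\alg{U}$ is a unipotent $\Q$-group, $\Lambda \cap \alg{N}$ has finite index in $\Gamma \cap \alg{U}$. So $\Lambda$ meets every $\Q$-subgroup of $\alg{U}$ in a Zariski dense lattice, and it suffices to show
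\begin{equation} \label{eq:goal}
\alg{N}^\gamma \subset \alg{U} \quad \text{for some simple root } \gamma.
\end{equation}
We identify algebraic groups with their complex points.

\medskip
Step 1: \emph{The inclusion \eqref{eq:goal} holds if $r < \rank_\R \alg{G}$.}\\[1ex]
The $\Q$-anisotropic part of $\alg{M}$ has positive real rank, so $\Gamma \cap \alg{M}$ is infinite. Let $\alg{M}^+$ be the unit component of its Zariski closure. It has positive dimension, and it is normal in $\alg{M}$ because the Zariski dense subgroup $\alg{M}(\Q)$ commensurates $\Gamma \cap \alg{M}$.

Let $n \in D$. We apply Lemma~\ref{lem:centralizer} to $\alg{S}$ and to $n\alg{S}n^{-1}$. For all $m$ in a finite index subgroup of $\Gamma \cap \alg{M}$, both $m$ and $nmn^{-1}$ lie in $\Lambda$, so that $nmn^{-1}m^{-1} \in \Lambda \cap \alg{N}$. Passing to the Zariski closure, first in $m$ and then in $n$, we obtain $[\alg{N}, \alg{M}^+] \subset \alg{U}$.

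If $\alg{M}^+$ acted trivially on all simple root spaces, it would centralize $\fn$ and the opposite nilpotent algebra, which is dual to $\fn$. These generate $\fg$, so $\alg{M}^+$ would be central, which is absurd. Hence $\alg{M}^+$ acts nontrivially on $\fg_\gamma$ for some simple root $\gamma$. The span of the spaces $(\Ad m - 1)\fg_\gamma$ for $m \in \alg{M}^+$ is a nonzero $\alg{M}$-submodule defined over $\Q$, so it is all of $\fg_\gamma$. Thus the Lie algebra of the normal subgroup $[\alg{N}, \alg{M}^+]$ of $\alg{N}$ is an ideal containing $\fg_\gamma$. This proves \eqref{eq:goal}.

\medskip
From now on, we assume $r = \rank_\R \alg{G} \ge 3$.

\medskip
Step 2: \emph{We may assume that for all $n \in D$ and all simple roots $\delta$, the torus $n\alg{S}n^{-1}$ satisfies \eqref{it:lox} or \eqref{it:minus} of Lemma~\ref{lem:rank-one}.}\\[1ex]
Let $D_\delta$ be the set of $n \in D$ for which \eqref{it:plus} holds. For these $n$, we have $n\alg{U}_\delta n^{-1} \subset \alg{U}$. If $D_\delta$ is Zariski dense, the same is true for all $n \in \alg{N}$, and we obtain $\alg{N}^\delta \subset \alg{U}$. Otherwise we remove the sets $D_\delta$ from $D$, which leaves a Zariski dense set. Replacing $\alg{S}$ by a conjugate under $\alg{N}(\Q)$, we can again arrange $1 \in D$. In particular, for each simple root $\delta$ there is an element
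\[ b_\delta \in \Lambda \cap \alg{G}_\delta \quad \text{with} \quad b_\delta \notin \alg{P}. \]

\medskip
Let $\Lambda_\delta$ be the group generated by all $\Lambda \cap n\alg{G}_\delta n^{-1}$ with $n \in D$, and let $\alg{H}_\delta$ be its Zariski closure. If $2\delta$ is not a root, we put $\varepsilon_\delta = \delta^\vee(-1)$, where the coroot $\delta^\vee$ is viewed as a cocharacter of $\alg{S} \cap \alg{G}_\delta$. The element $\varepsilon_\delta$ acts on $\fg_\rho$ by $(-1)^{\langle \rho, \delta^\vee \rangle}$. In particular, it is central in $\alg{G}_\delta$. Let $E_\delta$ be the group generated by the $\alg{N}$-conjugates of $\varepsilon_\delta$. For $x \in \fn$ with $\Ad(\varepsilon_\delta)x = -x$, we have
\begin{equation} \label{eq:odd}
\exp(2x) = \exp(x)\, \varepsilon_\delta \exp(-x)\, \varepsilon_\delta^{-1} \in E_\delta.
\end{equation}

\medskip
Step 3: \emph{If $2\delta$ is not a root, then $E_\delta \subset \alg{H}_\delta$.}\\[1ex]
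One of the alternatives \eqref{it:lox} and \eqref{it:minus} holds for a Zariski dense set of $n$. Suppose it is \eqref{it:lox}. The Zariski closure of the cyclic group generated by a loxodromic element of $\alg{G}_\delta(\R)$ contains the hyperbolic part of that element. It thus contains a one-dimensional $\R$-split torus. As $\alg{G}_\delta$ has real rank one, this torus is conjugate in $\alg{G}_\delta$ to the image of $\delta^\vee$, so it contains the central element $\varepsilon_\delta$. Hence $n\varepsilon_\delta n^{-1} \in \alg{H}_\delta$ for a Zariski dense set of $n$, and therefore for all $n \in \alg{N}$.

Suppose it is \eqref{it:minus}. Then $\alg{H}_\delta$ contains $n\alg{U}_{-\delta}n^{-1}$ for all $n \in \alg{N}$. The $\alg{U}_\delta$-conjugates of $\alg{U}_{-\delta}$ generate a normal $\Q$-subgroup of $\alg{G}_\delta$ of positive dimension, which must be $\alg{G}_\delta$. So $\alg{H}_\delta$ even contains all the groups $n\alg{G}_\delta n^{-1}$.

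\medskip
Step 4: \emph{If $\alpha$ and $\beta$ are orthogonal simple roots, then $[\alg{H}_\alpha, \alg{H}_\beta] \subset \alg{U}$.}\\[1ex]
Let $\alg{N}' \subset \alg{N}$ be the unipotent radical of the standard parabolic subgroup whose Levi factor has the simple roots $\alpha$ and $\beta$. The groups $\alg{G}_\alpha \alg{N}'$ and $\alg{G}_\beta \alg{N}'$ are normalized by $\alg{N}$, so they contain $\Lambda_\alpha$ and $\Lambda_\beta$, respectively. Since $\alg{G}_\alpha$ and $\alg{G}_\beta$ commute, we get $[\Lambda_\alpha, \Lambda_\beta] \subset \Lambda \cap \alg{N}' \subset \alg{U}$. Now pass to the Zariski closures.

\medskip
Step 5: \emph{The inclusion \eqref{eq:goal} holds if the relative root system is not of type $B_3$ or $BC_3$.}\\[1ex]
In this case, there are simple roots $\alpha$, $\gamma$, $\beta$ with $\alpha \perp \beta$ and
\[ \langle \gamma, \alpha^\vee \rangle = \langle \gamma, \beta^\vee \rangle = -1. \]
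Indeed, the Dynkin diagram contains a subdiagram of type $A_3$ or $C_3$, and we take for $\gamma$ its middle vertex. Neither $2\alpha$ nor $2\beta$ is a root. By Steps~3 and~4, we have $[E_\alpha, E_\beta] \subset \alg{U}$. For $x \in \fg_\gamma$, equation \eqref{eq:odd} with $\delta = \alpha$ gives $\exp(2x) \in E_\alpha$, and the commutator of this element with $\varepsilon_\beta$ is $\exp(4x)$. So $[E_\alpha, E_\beta]$ contains $\exp(\fg_\gamma)$. It is normalized by $\alg{N}$ because $E_\alpha$ and $E_\beta$ are. We conclude $\alg{N}^\gamma \subset \alg{U}$.

\medskip
Step 6: \emph{The inclusion \eqref{eq:goal} holds in types $B_3$ and $BC_3$.}\\[1ex]
The simple roots are $\alpha = e_1 - e_2$, $\gamma = e_2 - e_3$, and $\beta = e_3$. Step~3 applies to $\alpha$ and $\gamma$. For $i = 1, 2$, consider the $\alg{G}_\beta$-module
\[ V_i = \fg_{e_i - e_3} \oplus \fg_{e_i} \oplus \fg_{e_i + e_3}. \]
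Then $V_1 \oplus V_2$ is the sum of the root spaces with $\gamma$-coefficient one, so it generates $\Lie \alg{N}^\gamma$. We have to show that it lies in $\Lie \alg{U}$.

The group $\alg{U}' = \alg{U} \cap \alg{N}^\alpha$ is the Zariski closure of $\Lambda \cap \alg{N}^\alpha$. It is therefore normalized by $\Lambda_\beta$ and $\Lambda_\gamma$, hence by $b_\beta$ and $\alg{H}_\gamma$. Since $\langle \beta, \gamma^\vee \rangle = -1$, equation \eqref{eq:odd} shows that $\alg{H}_\gamma$ contains $\exp(\fg_\beta)$ and thus $\alg{U}_\beta$. As $b_\beta \notin \alg{P}$, the groups $\alg{U}_\beta$ and $b_\beta \alg{U}_\beta b_\beta^{-1}$ are opposite in $\alg{G}_\beta$ and generate it. So $\alg{G}_\beta$ normalizes $\alg{U}'$, and $W = V_1 \cap \Lie \alg{U}'$ is a $\alg{G}_\beta$-submodule defined over $\Q$.

The element $\varepsilon_\alpha$ acts by $-1$ on $V_1$, so $\exp(V_1) \subset \alg{H}_\alpha$. For $x \in V_1$, Step~4 shows that the curve $t \mapsto b_\beta \exp(tx) b_\beta^{-1} \exp(-tx)$ lies in $\alg{U}'$. Differentiating gives $(\Ad b_\beta - 1)x \in W$. So the noncentral element $b_\beta$ acts trivially on $V_1/W$. Since $\alg{G}_\beta$ is almost $\Q$-simple, all of $\alg{G}_\beta$ acts trivially on $V_1/W$. On the other hand, $[\Lie \alg{G}_\beta, V_1] = V_1$. This is because the two outer summands of $V_1$ have nonzero weights under $\alg{S} \cap \alg{G}_\beta$, while $\fg_{e_1} = [\fg_\beta, [\fg_\alpha, \fg_\gamma]]$ since the simple root spaces generate $\fn$ and $[\fg_\alpha, \fg_\beta] = 0$. Therefore $W = V_1$.

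Finally, $b_\alpha$ normalizes $\alg{U} \cap \alg{N}^\gamma$, so that $V_1 + \Ad(b_\alpha)V_1 \subset \Lie \alg{U}$. The group $\alg{P} \cap \alg{G}_\alpha$ preserves $V_1$, and the Weyl element of $\alg{G}_\alpha$ exchanges $V_1$ and $V_2$. As $b_\alpha \notin \alg{P}$, the Bruhat decomposition gives $V_1 + \Ad(b_\alpha)V_1 = V_1 \oplus V_2$.
\end{proof}

To deduce dimension rigidity, we use the main theorem of Benoist and Miquel~\cite{BM}: \emph{Let $G$ be a semisimple real algebraic group of real rank at least two, and let $U$ be the unipotent radical of a proper parabolic subgroup. A discrete Zariski dense subgroup of $G$ which contains an irreducible lattice of $U$ is a lattice in $G$.} Here a lattice of $U$ is irreducible if it meets each proper normal subgroup of $G$ trivially.

\begin{proof}[Proof of Theorem~\ref{thm:dimension}]
Now $\alg{G}$ is the $K$-group from the introduction. We apply the above to its restriction of scalars $\alg{G}'$, which has $\Q$-rank $\rank_K \alg{G}$ and real rank $\rank_\infty \alg{G}$. After passing to finite index subgroups, $\Gamma$ is neat and $H_\nu(\Lambda; A) \neq 0$ for some $A$.

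If $\rank_K \alg{G} = 0$, then $\St(\alg{G}') = \Z$. A nonzero $\Lambda$-symbol then satisfies $c(\gamma \cdot 1) \neq 0$ for all $\gamma \in \Gamma$, so $\Lambda$ has finite index.

Otherwise, admissibility implies that the real rank is at least two and that Theorem~\ref{thm:horospherical} applies. So $\Lambda$ contains an arithmetic subgroup of the unipotent radical $\alg{R}$ of a proper parabolic $K$-subgroup of $\alg{G}$. This lattice is irreducible, because a nontrivial unipotent element of $\alg{G}(K)$ is noncentral in every $\alg{G}(K_v)$.

We check that $\Lambda$ is Zariski dense in $\alg{G}'$ and not only in $\alg{G}$. The Lie algebra of its closure in $\alg{G}'$ is a $\Q$-subspace of $\Lie \alg{G}$ which contains the $K$-subspace $\sum_{\lambda \in \Lambda} \Ad(\lambda) \Lie \alg{R}$. The latter is a nonzero ideal by Zariski density in $\alg{G}$, so it is everything. Hence $\Lambda$ is a lattice in $\alg{G}'(\R)$ by the theorem of Benoist and Miquel, and $[\Gamma : \Lambda] < \infty$.
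\end{proof}

\section{Absolute profinite commensurability classification} \label{sec:classification}

From now on, $\alg{G}$ is a $K$-group as in the introduction. A second such pair $(L, \alg{H})$ is \emph{locally isomorphic} to $(K, \alg{G})$ if there is a bijection $v \mapsto w$ between the finite places of $K$ and $L$, together with isomorphisms $K_v \cong L_w$ over which $\alg{G}$ and $\alg{H}$ become isomorphic. This is the notion used in \cite{KK, BK}, stated place by place; see \cite{KK2} for the passage to the adelic formulation. The fields $K$ and $L$ then have the same zeta function and hence the same signature~\cite{Perlis}. We need the following case of a theorem of McReynolds and Spitler.

\begin{theorem}[{\cite[Theorem~1.7]{MS}}] \label{thm:ms}
Let $\Delta$ be a finitely generated residually finite group such that $\widehat{\Delta}$ is isomorphic to a compact open subgroup of $\alg{G}(\bbA^f_K)$. Then there are a number field $L$, a finite set $T$ of places of $L$ containing the infinite ones, and a simply connected absolutely almost simple $L$-group $\alg{H}$ with the following properties.
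\begin{enumerate}[(i)]
\item A finite index subgroup of $\Delta$ is isomorphic to a subgroup $\Lambda$ of a $T$-arithmetic subgroup of $\alg{H}(L)$.
\item There is a bijection between the finite places of $K$ and the places of $L$ outside $T$ such that corresponding completions are isomorphic, and $\alg{G}$ and $\alg{H}$ are isomorphic over these completions.
\end{enumerate}
\end{theorem}

\begin{lemma} \label{lem:ms-addendum}
In Theorem~\ref{thm:ms}, the set $T$ contains no finite place and $\Lambda$ is Zariski dense in $\alg{H}$.
\end{lemma}

\begin{proof}
Adding up the local degrees over a prime which lies below no place in $T$ gives $[L : \Q] = [K : \Q]$. For any prime $p$, the local degrees of the places of $L$ over $p$ and outside $T$ then already add up to $[L : \Q]$. This proves the first assertion.

Fix a place $w \mid p$ of $L$. The inclusion $\Lambda \subset \alg{H}(L_w)$ is bounded, so it extends to a continuous homomorphism on $\widehat{\Lambda}$. The image $C$ is an infinite compact $p$-adic Lie group. The group $\widehat{\Lambda}$ has an open subgroup $\prod_v C_v$, with $C_v \subset \alg{G}(K_v)$ compact open, whose image is a torsion-free pro-$p$ group. For $v \nmid p$, the factor $C_v$ is virtually pro-$\ell$ for a prime $\ell \neq p$, so it has trivial image. Therefore $\Lie C$ is a nonzero quotient of the $\Q_p$-Lie algebra $\bigoplus_{v \mid p} \Lie \alg{G}(K_v)$. Over an algebraic closure of $\Q_p$, the latter is a sum of simple Lie algebras of dimension $\dim \alg{G} = \dim \alg{H}$. Hence $\Lie C$ spans $\Lie \alg{H}(L_w)$ over $L_w$. Since the Zariski closure of $\Lambda$ contains $C$, it equals $\alg{H}$.
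\end{proof}

\begin{theorem} \label{thm:general}
Suppose $\alg{G}$ has CSP and let $\Gamma \subset \alg{G}(K)$ be an infinite arithmetic subgroup. Let $\Delta$ be a finitely generated residually finite group which is profinitely commensurable with $\Gamma$. Then $\Delta$ is virtually torsion-free, and there is a pair $(L, \alg{H})$ locally isomorphic to $(K, \alg{G})$ such that
\begin{enumerate}[(i)]
\item $\vhd \Delta \le \nu(\alg{H})$,
\item if equality holds and $\alg{H}$ is admissible, then $\Delta$ is commensurable with the arithmetic subgroups of $\alg{H}(L)$.
\end{enumerate}
\end{theorem}

\begin{proof}
By CSP and strong approximation, an open subgroup of $\widehat{\Delta}$ is isomorphic to a compact open subgroup of $\alg{G}(\bbA^f_K)$. It is the profinite completion of a finite index subgroup of $\Delta$. By Theorem~\ref{thm:ms} and Lemma~\ref{lem:ms-addendum}, the group $\Delta$ is virtually a Zariski dense subgroup of an arithmetic subgroup of $\alg{H}(L)$ for a locally isomorphic pair $(L, \alg{H})$. So $\Delta$ is virtually torsion-free and satisfies~(i). Theorem~\ref{thm:dimension} gives~(ii).
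\end{proof}

Corollary~\ref{cor:congruence-rigid} is the special case in which $(L, \alg{H})$ has to be isomorphic to $(K, \alg{G})$. For Theorem~\ref{thm:classification}, we still have to compare the split group with its locally isomorphic forms.

\begin{lemma} \label{lem:split-maximal}
Let $\alg{G}$ be split and let $(L, \alg{H})$ be locally isomorphic to $(K, \alg{G})$. Then $\nu(\alg{H}) \le \nu(\alg{G})$, with equality if and only if $\alg{H}$ is split.
\end{lemma}

\begin{proof}
The group $\alg{H}$ splits at all finite places, so it is of inner type by the Chebotarev density theorem. Let $\ell$ be its absolute rank and $r$ its $L$-rank. For an infinite place $w$, let $r_w$ be the $L_w$-rank and let $d_w$ be the real dimension of the unipotent radical of a minimal parabolic subgroup of $\alg{H}(L_w)$. Let $d_w^0$ be the corresponding number for the split form. The symmetric space of $\alg{H}(L_w)$ has dimension $d_w + r_w$. Since $K$ and $L$ have the same signature, we obtain
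\[ \nu(\alg{G}) - \nu(\alg{H}) = \sum_{w \mid \infty} (d_w^0 - d_w) + \Bigl( \sum_{w \mid \infty} (\ell - r_w) - (\ell - r) \Bigr). \]
Each term of the first sum is nonnegative, and it vanishes only if $\alg{H}$ is quasi-split, hence split, at $w$.

For an inner form, $\ell - r$ is the number of conjugacy classes of maximal parabolic subgroups without a member defined over $L$, and similarly for $\ell - r_w$. Projective homogeneous varieties over number fields satisfy the Hasse principle \cite{Harder, Borovoi}. So each such class has no member defined over $L_w$ for some place $w$, which has to be infinite. Hence the expression in large parentheses is nonnegative as well.

If $\nu(\alg{H}) = \nu(\alg{G})$, it follows that $r_w = \ell$ for all $w$, and then $r = \ell$. The converse is clear from the formula.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:classification}]
A split admissible group has higher rank, so it has CSP by \cite{BMS, Matsumoto, Serre}. Theorem~\ref{thm:general} and Lemma~\ref{lem:split-maximal} give
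\[ \vhd \Delta \le \nu(\alg{H}) \le \nu(\alg{G}) = \vhd \alg{G}(\cO_K). \]
In the case of equality, $\alg{H}$ is the split $L$-group of the same type as $\alg{G}$. It is admissible because $K$ and $L$ have the same signature. So $\Delta$ is commensurable with $\alg{G}(\cO_L)$. Conversely, $\vhd \alg{G}(\cO_L) = \vhd \alg{G}(\cO_K)$ whenever $L$ is locally isomorphic to $K$, again by Lemma~\ref{lem:split-maximal}.
\end{proof}

\section{Consequences for profinite and Grothendieck rigidity} \label{sec:consequences}

To pass from commensurability to isomorphism, we use adelic superrigidity \cite[Theorem~3.2]{KK} in the following special case. Let $\alg{G}$ be a simply connected absolutely almost simple $\Q$-group of higher rank, and let $\varphi$ be a homomorphism from an arithmetic subgroup to $\alg{G}(\bbA^f_\Q)$ whose image has open closure. Then on a finite index subgroup, $\varphi$ agrees with an endomorphism of the group scheme $\alg{G} \times_\Q \bbA^f_\Q$.

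\begin{proof}[Proof of Theorem~\ref{thm:over-z}]
The congruence kernel of $\alg{G}$ over $\Q$ is trivial \cite{BMS, Matsumoto}, so we can view $\Delta$ as a dense subgroup of $\alg{G}(\widehat{\Z})$. Let $\alg{Z}$ be the center and $\overline{\alg{G}}$ the adjoint group of $\alg{G}$.

\medskip
Step 1: \emph{We may assume that $\Delta \cap \alg{G}(\Z)$ has finite index in both $\Delta$ and $\alg{G}(\Z)$.}\\[1ex]
By Theorem~\ref{thm:classification}, there is an isomorphism from a finite index subgroup of $\alg{G}(\Z)$ onto a finite index subgroup of $\Delta$. After shrinking the subgroups, adelic superrigidity shows that it is the restriction of an endomorphism $\eta = (\eta_p)_p$ of $\alg{G} \times_\Q \bbA^f_\Q$. As $\eta$ maps a compact open subgroup onto a compact open subgroup, each $\eta_p$ is an automorphism, and almost all $\eta_p$ preserve $\alg{G}(\Z_p)$. So $\eta$ is an automorphism of the topological group $\alg{G}(\bbA^f_\Q)$.

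Each $\eta_p^{-1}$ is the product of an element of $\overline{\alg{G}}(\Q_p)$ and a diagram automorphism defined over $\Z$. Thus $\eta^{-1}(\alg{G}(\widehat{\Z}))$ is the conjugate of $\alg{G}(\widehat{\Z})$ by an element of $\overline{\alg{G}}(\bbA^f_\Q)$. By the Iwasawa decomposition and because $\Q$ has class number one, we have $\overline{\alg{G}}(\bbA^f_\Q) = \overline{\alg{G}}(\Q)\, \overline{\alg{G}}(\widehat{\Z})$. So we can choose the conjugating element $g$ in $\overline{\alg{G}}(\Q)$. Now replace $\Delta$ by $g^{-1}\eta^{-1}(\Delta)g$.

\medskip
Step 2: \emph{We have $\Delta \subset \alg{G}(\Z)\, \alg{Z}(\widehat{\Z})$.}\\[1ex]
Let $d = (d_p)_p \in \Delta$. Conjugation by $d$ maps a finite index subgroup of $\alg{G}(\Z)$ into $\alg{G}(\Z)$. By Zariski density, the inner automorphisms given by the $d_p$ are defined over $\Q$ and are all equal. They define an element $\overline{d} \in \overline{\alg{G}}(\Q)$ which lifts to $\alg{G}(\Q_p)$ for every $p$.

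The obstruction to lifting $\overline{d}$ to $\alg{G}(\Q)$ lies in $H^1(\Q, \alg{Z})$, which is a product of groups $\Q^\times/(\Q^\times)^m$. A rational number which is an $m$-th power in every $\Q_p$ is an $m$-th power in $\Q$: the valuations show this up to sign, and $-1$ is not a square in $\Q_3$. So the obstruction vanishes, and $d = \gamma z$ with $\gamma \in \alg{G}(\Q)$ and $z \in \prod_p \alg{Z}(\Q_p) = \alg{Z}(\widehat{\Z})$. It follows that $\gamma \in \alg{G}(\Q) \cap \alg{G}(\widehat{\Z}) = \alg{G}(\Z)$.

\medskip
Step 3: \emph{We have $\Delta = \alg{G}(\Z)$.}\\[1ex]
The group $\alg{G}(\Z)$ is generated by root elements, and in rank at least three the Chevalley commutator relations show that it is perfect. The finitely generated group $\Delta$ has the same finite quotients, so it is perfect, too. Step~2 yields $\Delta = [\Delta, \Delta] \subset \alg{G}(\Z)$. Being of finite index and dense in the profinite completion, $\Delta$ is all of $\alg{G}(\Z)$.
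\end{proof}

The remaining results use the well-known fact that finite coefficients detect the dimension of an arithmetic group. We include the short argument.

\begin{lemma} \label{lem:top-class}
Every arithmetic subgroup $\Gamma \subset \alg{G}(K)$ has a neat finite index subgroup $\Gamma_0$ such that $H^{\nu(\alg{G})}(\Gamma_1; \bbF_2) \neq 0$ for all finite index subgroups $\Gamma_1 \subset \Gamma_0$.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:symbols} and universal coefficients, it suffices to find a nonzero $\Gamma_0$-invariant homomorphism from the Steinberg module to $\bbF_2$. This is trivial if $\rank_K \alg{G} = 0$. Otherwise, fix an apartment and a finite place $v$. The chambers of the apartment are finitely many distinct points of a flag variety over $K_v$. So they lie in distinct orbits of a small compact open subgroup of $\alg{G}(K_v)$, and hence of a neat finite index subgroup $\Gamma_0 \subset \Gamma$. Summing the coefficients of a cycle over one of these $\Gamma_0$-orbits defines an invariant homomorphism to $\bbF_2$ which is nonzero on the apartment.
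\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:grothendieck}]
Since $\Delta$ is residually finite and $\widehat{\varphi}$ is injective, we can regard $\Delta$ as a subgroup of $\Gamma$. It is dense in the profinite topology. So $\Delta$ and $\Gamma$ have the same closure in $\alg{G}(K_v)$ for each finite place $v$, and $\Delta$ is Zariski dense in $\alg{G}$ by the Borel density theorem.

Let $\Gamma_0$ be as in Lemma~\ref{lem:top-class} and put $V = \bbF_2[\Gamma/\Gamma_0]$. The group $\Delta$ acts transitively on $\Gamma/\Gamma_0$. By Shapiro's lemma, the assumption on $\varphi^*$ thus gives $H^{\nu(\alg{G})}(\Delta \cap \Gamma_0; \bbF_2) \neq 0$. This vector space is dual to the corresponding homology group, so $\vhd \Delta = \vhd \Gamma$. By Theorem~\ref{thm:dimension}, the index of $\Delta$ is finite, and density gives $\Delta = \Gamma$.
\end{proof}

If the classifying spaces of two groups have equivalent profinite homotopy types, then the groups have isomorphic profinite completions, and their cohomology groups with coefficients in corresponding finite modules agree~\cite{AM}. This is all the information we need.

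\begin{corollary} \label{cor:homotopy-type}
Let $\alg{G}$ be split and admissible, and let $\Delta$ be finitely generated and residually finite. Suppose there is an isomorphism $\widehat{\Delta} \cong \widehat{\alg{G}(\cO_K)}$ such that $H^*(\Delta; V) \cong H^*(\alg{G}(\cO_K); V)$ as graded groups for all finite modules $V$. Then $\Delta$ is commensurable with $\alg{G}(\cO_L)$ for a number field $L$ locally isomorphic to $K$. If $K = \Q$, then $\Delta \cong \alg{G}(\Z)$.
\end{corollary}

\begin{proof}
Put $\Gamma = \alg{G}(\cO_K)$ and identify $\widehat{\Delta}$ with $\widehat{\Gamma}$. By Theorem~\ref{thm:classification}, there is an open subgroup $C \subset \widehat{\Gamma}$ such that $\Delta \cap C$ is torsion-free. We can assume that $\Gamma \cap C$ lies in the group $\Gamma_0$ of Lemma~\ref{lem:top-class}. Taking $V = \bbF_2[\widehat{\Gamma}/C]$, we obtain
\[ H^{\nu(\alg{G})}(\Delta \cap C; \bbF_2) \cong H^{\nu(\alg{G})}(\Gamma \cap C; \bbF_2) \neq 0. \]
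Hence $\vhd \Delta \ge \vhd \Gamma$, and Theorems~\ref{thm:classification} and~\ref{thm:over-z} apply.
\end{proof}

\end{document}
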